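# The Lee–Yang theorem for vector ferromagnets and quantum anharmonic crystals in every spin dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lee–Yang theorem for the isotropic $O(N)$ ferromagnet for every $N$ and on every finite graph. It was previously known for $N\le3$. The theorem also covers $|\varphi|^4$ lattice fields and quantum anharmonic crystals. The proof rests on one fact: the heat flow preserves polynomials with no zeros in the tube over the light cone. We deduce, for all $N$, that the translation-invariant Gibbs measure is unique exactly when the pressure is differentiable in the field. We also obtain a Simon inequality and the existence of a critical point.

## 1. Introduction

### 1.1 Previous results

Kargol, Kondratiev and Kozitsky [KKK] developed a theory of phase transitions for crystals of $N$-dimensional quantum anharmonic oscillators. They left two questions open.

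- Does quantum stabilization imply uniqueness of the Gibbs state when $N\ge2$ (their §4.6)?
- Is non-uniqueness equivalent to non-differentiability of the pressure (their §3.6)?

The standard tools for such questions are the FKG inequality and the Lee–Yang theorem. For general $N$, both are missing even in the classical model. To my knowledge, the best previous results are the following.

*Lee–Yang theorem.* The case $N=1$ is treated in [LY, SG, N1]. The cases $N=2,3$ follow from the theorem for quantum spins [A, SF, DN]. Lieb and Sokal [LS] treated general two-component models, and $N\ge3$ for sufficiently anisotropic interactions. The isotropic case $N\ge4$ is Conjecture 9.2.27 of Simon's book [S2], as quoted in [K]. It is known for hierarchical models and, by Kozitsky's recent work [K], for the one-dimensional chain with $N$ even.

*Uniqueness.* Vanishing spontaneous magnetization implies uniqueness for $N=1$ [R, LM], including scalar quantum crystals [KP]. For plane rotators it implies uniqueness among translation-invariant states [BFL, MMP]. For general $N$, uniqueness even among translation-invariant states is described in [GM1, Remark 4] as out of reach without Griffiths' second inequality.

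*Decay of correlations.* A mass gap in nonzero field is known for $N\le3$ [FR]. For all $N$ it is known for transverse correlations [LT]. Simon's inequality is known for $N\le4$ [S1, AS].

### 1.2 The Lee–Yang theorem

Let $N\ge2$. For $z\in\mathbb C^N$ write $z=(z_1,z')$ and $z\cdot w=\sum_j z_jw_j$. Define the open convex cone
$$\Omega=\{z\in\mathbb C^N:\ \operatorname{Re}z_1>|\operatorname{Im}z'|\}.$$
Let $\mathcal P_n$ be the set of nonzero entire functions on $(\mathbb C^N)^n$ that are locally uniform limits of polynomials without zeros in $\Omega^n$. By Hurwitz's theorem, such functions have no zeros in $\Omega^n$.

Call a nonzero $O(N)$-invariant measure $\lambda$ on $\mathbb R^N$ *admissible* if $\int e^{|u|^p}d\lambda<\infty$ for some $p>2$ and, for every $a\ge0$, the function $s\mapsto\int e^{su_1-a|u|^2}d\lambda$ has only imaginary zeros. There are two main examples.

- The uniform measure on a sphere is admissible, because the Bessel function $J_{N/2-1}$ has only real zeros.
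- The measures $e^{-V(u)}du$ with
$$V(u)=a|u|^2+b|u|^4,\qquad a\in\mathbb R,\ b>0,$$
are admissible. Indeed, $\int e^{su_1-V(u)}du$ has only imaginary zeros for all such $a,b$ and all $N$ ([KM]; see also [K, Proposition 2.3]).

**Theorem A.** *Let $\lambda_1,\dots,\lambda_n$ be admissible. For $1\le x\le y\le n$ let $K_{xy}=J_{xy}\oplus B_{xy}$, where $B_{xy}$ is a real $(N-1)\times(N-1)$ matrix of operator norm at most $J_{xy}$. Then*
$$Z(h_1,\dots,h_n)=\int\exp\Big(\sum_{x\le y}\sigma_x\cdot K_{xy}\sigma_y+\sum_xh_x\cdot\sigma_x\Big)\prod_x\lambda_x(d\sigma_x)$$
*belongs to $\mathcal P_n$. In particular, $Z\ne0$ whenever $h_x=\zeta_xe_1$ with $\operatorname{Re}\zeta_x>0$ for all $x$.*

The isotropic ferromagnet is the case $K_{xy}=J_{xy}I$.

### 1.3 Gibbs measures and the critical point

We treat classical and quantum models together. The spin at $x$ is a continuous loop $\omega_x:\mathbb T\to\mathbb R^N$, where $\mathbb T=\mathbb R/\mathbb Z$. The single-site law $\lambda$ is one of the following.

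- *Rotator:* the loop is constant and uniform on the unit sphere.
- *Lattice field:* the loop is constant, with density proportional to $e^{-V}$.
- *Quantum crystal:* $\lambda(d\omega)\propto\exp(-\int_{\mathbb T}V(\omega(\tau))d\tau)\,\lambda_0(d\omega)$. Here $\lambda_0$ is the centred Gaussian measure with covariance $(-m\partial_\tau^2+a_0)^{-1}\otimes I$, with $m,a_0>0$.

The third is the model of [KKK] with quartic potential and imaginary time rescaled to period $1$. The temperature is arbitrary and is absorbed into the parameters.

Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2(\mathbb T)$ product and norm, and a bar for the time average. Let $\varphi_x,\psi_x$ be the first two components of $\omega_x$, and let $\omega'_x$ consist of components $2,\dots,N$. We apply the field along $e_2$:
$$\mu_{\Lambda,h}(d\omega)=\frac1{Z_\Lambda(h)}\exp\Big(\sum_{\{x,y\}\subset\Lambda}J_{xy}(\omega_x,\omega_y)+h\sum_{x\in\Lambda}\bar\psi_x\Big)\prod_{x\in\Lambda}\lambda(d\omega_x).$$

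On $\mathbb Z^d$, let $J\ge0$ be translation invariant with finite range $R$. Lattice distances are taken in the sup norm. Let $p(h)=\lim|\Lambda|^{-1}\log Z_\Lambda(h)$ along cubes, and let $m_*=p'(0+)$. Let $\mathcal G(h)$ be the set of translation-invariant Gibbs (DLR) measures $\nu$ with $\nu(\|\omega_0\|^2)<\infty$. For the crystal, these are the translation-invariant tempered Euclidean Gibbs measures of [KKK].

**Theorem B.** *In all three models, for all $N\ge2$ and $d\ge1$:*

1. *$Z_\Lambda(h)\neq0$ for $\operatorname{Re}h\ne0$, and $p$ extends holomorphically to $\operatorname{Re}h>0$.*
2. *For $h>0$, $\mathcal G(h)$ has exactly one element. In it, all covariances between components of $\bar\omega_0$ and $\bar\omega_x$ are bounded in modulus by $Ch^{-1}e^{-ch|x|}$. The constants $c,C>0$ are uniform for bounded $h$.*
3. *$\mathcal G(0)$ has exactly one element with $\nu(\bar\psi_0)=m_*$. It is the only element if and only if $m_*=0$.*

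Thus $\mathcal G(h)$ is a singleton exactly when $p$ is differentiable at $h$.

**Corollary.** *For every $N\geq2$ and every temperature, $\mathcal G(0)$ is a singleton in the following cases.*

(a) *The rotator model on $\mathbb Z^2$.*

(b) *The quantum crystal under the stabilization condition $\sum_yJ_{0y}<m\Delta_m^2$ of [KKK]. Here the units are those of [KKK], and $\Delta_m$ is the least eigenvalue spacing of the corresponding scalar oscillator.*

Part (a) does not use the recently announced proof of exponential decay in two dimensions (see [GM2]).

**Theorem C.** *In any of the three models let $h=0$, and let $G(x,y)$ be the expectation of $\bar\varphi_x\bar\varphi_y$.*

1. *For any finite $\Lambda$, any couplings $J\ge0$, and $o\in S\subset\Lambda$, $z\in\Lambda\setminus S$,*
$$G(o,z)\le\sum_{x\in S,\ y\notin S}J_{xy}\,\big(G(o,x)+G(o,y)\big)\big(G(x,z)+G(y,z)\big).$$
2. *For nearest-neighbour coupling $J$, let $\chi_L(J)=\sum_xG(0,x)$ on the torus of side $2L$. Then $\mathcal D=\{J\geq 0:\sup_L\chi_L(J)<\infty\}$ is open in $[0,\infty)$. For $J\in\mathcal D$, $\mathcal G(0)$ is a singleton and its two-point function $G$ decays exponentially.*
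3. *Let $d\ge3$ and suppose that $J_c=\inf([0,\infty)\setminus\mathcal D)$ is finite. Then the infinite-volume susceptibility diverges as $J\uparrow J_c$. At $J_c$, some measure in $\mathcal G(0)$ satisfies*
$$\lim_{x\to\infty}G(0,x)=0,\qquad\inf_{r\ge0}\sum_{r\le|x|\le r+1}G(0,x)>0 .$$

For $d\geq3$, $J_c$ is finite for rotators and for double-well potentials [FSS; KKK, §3.3].

**Scope.** Uniqueness is proved only among translation-invariant measures. We do not prove that $\mathcal D$ is an interval, or that $m_*=0$ at $J_c$. Admissibility is stronger than the single-spin hypothesis of [N1, LS], which involves only $a=0$.

## 2. The heat flow and the tube

**Proposition 2.1.** *If a polynomial $g$ on $\mathbb C^N$ has no zeros in $\Omega$, then neither does $g_t=e^{t\Delta}g$ for any $t\ge0$. Here $\Delta=\sum_j\partial_j^2$.*

Following zeros under the heat flow is classical in one variable; see [dB]. Here we combine it with the Lorentz symmetry of $\Omega$ and study an extremal counterexample.

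*Proof.* Let $\mathcal H_k$ be the set of polynomials of degree at most $k$ with no zeros in $\Omega$. We use induction on $k$, the case $k=0$ being trivial.

*Step 1: if $g\in\mathcal H_k$ is not constant, then $\partial_1g\in\mathcal H_{k-1}$.* Let $g$ have degree $l$. Its top homogeneous part is $\lim_{r\to\infty}r^{-l}g(rz)$, so by Hurwitz's theorem it does not vanish at $e_1$. Hence $g(\cdot,z')$ has degree $l$ for every $z'$. Its zeros lie in the half-plane $\operatorname{Re}z_1\le|\operatorname{Im}z'|$. By the Gauss–Lucas theorem, so do those of its derivative.

*Step 2: symmetry.* The following maps preserve $\Omega$ and commute with $\Delta$:

- translations by $i\mathbb R\times\mathbb R^{N-1}$;
- real orthogonal transformations of $z'$;
- the complex rotations $(z_1,z_2)\mapsto(z_1\cosh\theta-iz_2\sinh\theta,\ iz_1\sinh\theta+z_2\cosh\theta)$, for $\theta\in\mathbb R$.

The last maps act on $(\operatorname{Re}z_1,\operatorname{Im}z_2)$ as Lorentz boosts. For $z\in\Omega$, some composition of these maps sends $\ell(z)e_1$ to $z$, where
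$$\ell(z)=\big((\operatorname{Re}z_1)^2-|\operatorname{Im}z'|^2\big)^{1/2}.$$
Precomposing with dilation by $\ell(z)$ gives an affine bijection $A$ of $\Omega$ such that
$$g_t(z)=(g\circ A)_{t/\ell(z)^2}(e_1).\tag{2.1}$$

*Step 3: an extremal counterexample.* Suppose the claim fails for $\mathcal H_k$. By (2.1),
$$t_*=\inf\{t\ge0:\ g_t(e_1)=0\text{ for some }g\in\mathcal H_k\}$$
is finite. By Hurwitz's theorem, the elements of $\mathcal H_k$ with unit coefficient norm form a compact set. So the infimum is attained by some $g$. Since $g(e_1)\ne0$, we have $t_*>0$ and $g$ is not constant.

By (2.1) and minimality, a zero $z\in\Omega$ of $g_t$ satisfies $t/\ell(z)^2\ge t_*$. Hence, for all $t>0$ and all $z\in\mathbb C^N$,
$$g_t(z)=0\quad\Longrightarrow\quad\operatorname{Re}z_1\le\big(t/t_*+|\operatorname{Im}z'|^2\big)^{1/2}.\tag{2.2}$$

*Step 4: the motion of the extremal zero.* Step 1 and the induction hypothesis give $\partial_1g_{t_*}(e_1)\ne0$. So near $(t_*,e_1)$ the zeros of $g_t(z)$ form a holomorphic graph $z_1=\zeta(t,z')$, with $\zeta(t_*,0)=1$. At this point (2.2) is an equality.

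Varying real $t$, then complex $z'$, then real $z'$ in (2.2), we obtain at $(t_*,0)$
$$\operatorname{Re}\partial_t\zeta=\frac1{2t_*},\qquad\nabla_{z'}\zeta=0,\qquad\operatorname{Re}\Delta_{z'}\zeta\le0.\tag{2.3}$$

Differentiate $g_t(\zeta(t,z'),z')=0$ and use $\nabla_{z'}\zeta=0$. At $(t_*,e_1)$ this gives
$$\partial_tg_t=-\partial_t\zeta\,\partial_1g_t,\qquad\Delta_{z'}g_t=-\Delta_{z'}\zeta\,\partial_1g_t.$$
The heat equation therefore yields
$$\partial_t\zeta=\Delta_{z'}\zeta-\frac{\partial_1^2g_{t_*}(e_1)}{\partial_1g_{t_*}(e_1)}=\Delta_{z'}\zeta-2\sum_j\frac1{1-\zeta_j},$$
where the $\zeta_j\neq1$ are the other zeros of $g_{t_*}(\cdot,0)$, counted with multiplicity. By (2.2), $\operatorname{Re}\zeta_j\le1$. Hence $\operatorname{Re}\partial_t\zeta\le0$, contradicting (2.3). ∎

**Remark.** For $N\le2$, the method of [LS] uses that $\exp(J\partial_z\cdot\partial_w)$ preserves the absence of zeros. This fails for $N\ge3$. The polynomial $P=(z_1+w_1)^2+(z'-w')\cdot(z'-w')$ has no zeros in $\Omega^2$, but its image $P-2J(N-2)$ does. We avoid this operator by completing the square.

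## 3. Proof of Theorem A

*Gaussian averages.* Let $L:\mathbb C^N\to(\mathbb C^N)^n$ be linear with $L\overline\Omega\subset\overline\Omega^{\,n}$, and let $\xi$ be a standard Gaussian vector in $\mathbb R^N$. If a polynomial $P$ has no zeros in $\Omega^n$, then neither does the polynomial
$$h\mapsto\mathbb E\,P(h+L\xi).\tag{3.1}$$
To see this, fix $h\in\Omega^n$ and choose $\delta>0$ with $h-\delta Le_1\in\Omega^n$. Since $\Omega+\overline\Omega\subset\Omega$, the polynomial $g(z)=P(h-\delta Le_1+Lz)$ has no zeros in $\Omega$. The value in (3.1) is $g_{1/2}(\delta e_1)$, which is nonzero by Proposition 2.1.

*Completing the square.* Every real contraction is a convex combination of orthogonal matrices. So the quadratic form in $Z$ is a finite sum of terms
$$c\,\sigma_x\cdot O\sigma_y=\tfrac c2|\sigma_x+O\sigma_y|^2-\tfrac c2|\sigma_x|^2-\tfrac c2|\sigma_y|^2,$$
where $c>0$, $O$ is orthogonal and $Oe_1=e_1$. We have
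$$\exp\big(\tfrac c2|\sigma_x+O\sigma_y|^2\big)=\mathbb E\,e^{(L\xi)\cdot\sigma},$$
where $Lz$ is the sum of $\sqrt c\,z$ in slot $x$ and $\sqrt c\,O^Tz$ in slot $y$. This $L$ maps $\overline\Omega$ into $\overline\Omega^{\,n}$. Thus, with independent $\xi_k$ and some $a_x\ge0$,
$$Z(h)=\mathbb E\prod_xf_x\Big(h_x+\sum_k(L_k\xi_k)_x\Big),\qquad f_x(z)=\int e^{z\cdot u-a_x|u|^2}\lambda_x(du).\tag{3.2}$$

*Single sites.* Young's inequality gives $|f_x(z)|\le Ce^{|z|^q}$ for some $q<2$. By rotation invariance, $f_x$ is an entire function of $z\cdot z$ of order less than one. Admissibility and Hadamard's theorem give
$$f_x(z)=f_x(0)\prod_j\big(1+z\cdot z/r_j^2\big),\qquad r_j>0.$$

Every complex vector $w$ satisfies
$$2\big(\operatorname{Im}\sqrt{w\cdot w}\big)^2=|w\cdot w|-\operatorname{Re}(w\cdot w)\le2|\operatorname{Im}w|^2.$$
Taking $w=(z',r_j)$ shows that $z\cdot z+r_j^2=0$ forces $|\operatorname{Re}z_1|\le|\operatorname{Im}z'|$. So the partial products have no zeros in $\Omega$.

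Replace each $f_x$ in (3.2) by a partial product. By repeated use of (3.1), the result is a polynomial without zeros in $\Omega^n$. The partial products are bounded by $f_x(|z|e_1)\le Ce^{|z|^q}$. By dominated convergence, these polynomials converge locally uniformly to $Z$. Finally, $Z(0)>0$. ∎

We will use two closure properties. The set $\mathcal P_n\cup\{0\}$ is closed under locally uniform limits. Also, if $f\in\mathcal P_n$ and $A$ is complex affine with $A(\Omega^k)\subset\overline\Omega^{\,n}$, then $f\circ A\in\mathcal P_k\cup\{0\}$. For the latter, add $\delta e_1$ in every slot and let $\delta\downarrow0$.

## 4. Domination by transverse correlations

Write $\omega(u)=\omega_x(\tau)$ for $u=(x,\tau)$. A *pin* at $u$ is a factor
$$\exp\big(-\tfrac s2|\omega'(u)-c|^2\big),\qquad 0\le s\le1,\quad c\in\mathbb R^{N-1}.$$

Fix $M\ge1$. Start from $\mu_{\Lambda,h}$ on any finite set $\Lambda$, with $J\ge0$, $\max_x\sum_yJ_{xy}\le M$ and $0\le h\le M$. Multiply by at most $M$ pins per site, each with $|c|\le M$, and normalize. We call the resulting measure $\rho$ *regular* and put
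$$T_\rho(u,v)=\rho(\varphi(u)\varphi(v)).$$
Constants below may depend on $M$ and on the model, but never on $\Lambda$.

**Lemma 4.1.** *Let $\rho$ be regular.*

(i) *If each of $X_1,\dots,X_k$ is a value $\omega(u)$ or an average $\bar\omega_x$, then $\rho(\exp\sum_jz_j\cdot X_j)$ belongs to $\mathcal P_k$.*

(ii) *Given $\omega'$, the field $\varphi$ is an even scalar ferromagnet whose law does not depend on $h$ or on the pins. It satisfies Griffiths' first inequality and, in any external field, the FKG inequality. In particular, for bounded $f$,*
$$|\rho(\varphi(u)\varphi(v)f(\omega'))|\le\|f\|_\infty\,T_\rho(u,v).\tag{4.1}$$

(iii) *Let $W(\omega_x)=\|\omega_x\|_{C^{1/4}}+\|\omega_x\|^2$. Then $\rho(e^{W(\omega_x)})\le C$. This remains true if $\rho$ is reweighted by $e^{M\|\omega_y\|^2}$ at an arbitrary set of sites $y$.*

*Proof.* (i) Up to a constant, a pin equals
$$e^{-s|\omega(u)|^2/2}\;e^{s\varphi(u)^2/2}\;e^{sc\cdot\omega'(u)}.$$
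The first factor preserves admissibility. The second is an on-site coupling allowed in Theorem A. The third, like the field $he_2$, translates the Laplace transform by a real vector orthogonal to $e_1$, and such vectors lie in $\overline\Omega$. Theorem A and the closure properties settle the two classical models.

For the crystal, take a mesh in $\mathbb T$ containing all marked times, and replace all time integrals by Riemann sums. By Mehler's formula, the marginal of $\lambda_0$ on the mesh is a ferromagnetic Gaussian chain. We therefore obtain a pinned ferromagnetic lattice field with quartic potentials, to which the classical case applies. As the mesh is refined, the weights relative to $\lambda_0^{\otimes\Lambda}$ converge pointwise. They are uniformly bounded, because the quartic term dominates. Dominated convergence and Fernique's theorem give locally uniform convergence of the Laplace transforms.

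(ii) The form of the conditional law is immediate. For rotators it is an Ising model with spins $\pm(1-|\omega_x'|^2)^{1/2}$. For the crystal, the classical inequalities pass to the limit in the same discretization.

(iii) Given the other spins, $\omega_x$ has law proportional to $w(\omega_x)e^{(g,\omega_x)}\lambda(d\omega_x)$, where
$$g=he_2+\sum_yJ_{xy}\omega_y,\qquad e^{-C(1+\|\omega_x\|_\infty^2)}\le w(\omega_x)\le e^{M\|\omega_x\|^2}.$$
By Fernique's theorem and quartic growth, $\int e^{W+K\|\omega\|^2}d\lambda<\infty$ for every $K$. Apply $|(g,\omega_x)|\le\delta\|g\|^2+\|\omega_x\|^2/(4\delta)$ in numerator and denominator, with $\delta=1/(8M^2)$. The conditional expectation of $e^{W(\omega_x)}$ is then at most
$$Ce^{2\delta\|g\|^2}\le C'\exp\Big(\sum_y\frac{J_{xy}}{2M}W(\omega_y)\Big).$$
By Hölder's inequality, the finite number $A=\max_x\rho(e^{W(\omega_x)})$ satisfies $A\le C'A^{1/2}$. ∎

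Part (iii) has two standard consequences. First, $|\partial_{J_{xy}}\log Z_\Lambda|\le C$ and $|\partial_h\log Z_\Lambda|\le C|\Lambda|$. Cutting bonds then shows that $p$ exists and is the same on cubes and tori. Second, the torus measures are tight and all their local moments are uniformly integrable. The DLR kernels are continuous in the parameters and the boundary condition. So limit points along growing tori with converging parameters lie in $\mathcal G$ at the limiting parameters.

**Lemma 4.2.** *Let $\rho$ be regular.*

(a) *For unit vectors $a,b\in\mathbb R^{N-1}$,*
$$|\operatorname{Cov}_\rho(a\cdot\omega'(u),\,b\cdot\omega'(v))|\le T_\rho(u,v).$$
*This also holds after tilting $\rho$ by the exponential of a real linear combination of values of $\omega'$.*

(b) *Let $P$ and $Q$ be polynomials of degree at most two in $(\omega(u_j))_{j\le k}$ and $(\omega(v_l))_{l\le k}$ respectively. Then*
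$$|\operatorname{Cov}_\rho(P,Q)|\le C\sum_{j,l}T_\rho(u_j,v_l).$$
*Here $C$ depends on $k$ and on a bound for the coefficients, but not on the points.*

*Proof.* For real parameters with $|a_j|<\alpha_j<1$ and $|b_l|<\beta_l<1$, put
$$A=\sum_j\big(-i\alpha_j\varphi(u_j)+a_j\cdot\omega'(u_j)\big),\qquad B=\sum_l\big(-i\beta_l\varphi(v_l)+b_l\cdot\omega'(v_l)\big).$$
Let $f(s,t)=\rho(e^{sA+tB})$. By the symmetry $\varphi\to-\varphi$, $f$ is real on $\mathbb R^2$. By Lemma 4.1(iii), $|f-1|\le\frac12$ for complex $|s|,|t|\le2r$, with a uniform $r>0$.

Let $\mathbb H$ be the upper half-plane. For $s\in\mathbb H$ we have $s(-i\alpha_j,a_j)\in\Omega$. So $f$ is a locally uniform limit of polynomials without zeros in $\mathbb H^2$. Factoring these in $s$ gives $\operatorname{Im}(-\partial_sf/f)\ge0$ on $\mathbb H^2$.

Fix $s\in[-r,r]$. By Hurwitz's theorem, $f(s,\cdot)$ has no zeros in $\mathbb H$. Hence $t\mapsto-\partial_sf/f$ is holomorphic with nonnegative imaginary part on $\mathbb H$, and it is analytic and real on $(-2r,2r)$. Its Nevanlinna representation gives
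$$D(s,t):=-\partial_s\partial_t\log f=b(s)+\int_{|y|\ge2r}\frac{\pi_s(dy)}{(y-t)^2},\qquad b(s)\ge0,\quad\pi_s\ge0 .$$
The same holds with $s$ and $t$ exchanged. Therefore, on $[-r,r]^2$,
$$D\ge0,\qquad|\partial_s^nD|,\ |\partial_t^nD|\le(n+1)!\,r^{-n}D.\tag{4.2}$$
(The inequality $D\ge0$ is the Rayleigh inequality for stable polynomials; compare [B].)

At the origin,
$$D(0,0)=\sum_{j,l}\Big(\alpha_j\beta_lT_\rho(u_j,v_l)-\operatorname{Cov}_\rho\big(a_j\cdot\omega'(u_j),\,b_l\cdot\omega'(v_l)\big)\Big).$$
Its nonnegativity for $k=1$ gives (a). This argument needs only the symmetry and Lemma 4.1(i), and both survive the stated tilts.

For (b), let $\Sigma=\sum_{j,l}T_\rho(u_j,v_l)$. By (a), $D(0,0)\le2\Sigma$. By (4.2) and Gronwall's lemma, $D$ and its pure derivatives up to order four are $O(\Sigma)$ on the square.

To bound the mixed derivative, let $E$ be $D$ times a fixed smooth cutoff supported in the square and equal to $1$ near the origin. Then $E$, $\partial_s^4E$ and $\partial_t^4E$ are $O(\Sigma)$ in $L^2$. By Cauchy–Schwarz,
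$$|\partial_s\partial_tD(0,0)|\le C\int|\xi\eta|\,|\hat E|\,d\xi\,d\eta\le C\|(1+\xi^4+\eta^4)\hat E\|_2\le C\Sigma.$$

So the joint cumulants of one or two copies of $A$ with one or two copies of $B$ are $O(\Sigma)$. They are polynomials in $(\alpha,a,\beta,b)$, and the bound holds on a fixed open set. Their coefficients are therefore $O(\Sigma)$. Thus every cumulant of one or two coordinates from the first group with one or two from the second is $O(\Sigma)$. In the cumulant expansion of $\operatorname{Cov}_\rho(P,Q)$, every term contains such a factor, and the other factors are bounded by Lemma 4.1(iii). ∎

**Ward identity.** For $S\subset\Lambda$, let $L_S$ be the derivation with $L_S\varphi_x=\psi_x$ and $L_S\psi_x=-\varphi_x$ for $x\in S$, vanishing on all other coordinates. If $\rho\propto e^H\lambda^{\otimes\Lambda}$ is regular, rotation invariance of $\lambda$ gives, for polynomial observables $f$,
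$$\rho(L_Sf)+\rho(f\,L_SH)=0.\tag{4.3}$$

## 5. Proof of Theorem B

Rotate the field to $e_1$. Lemma 4.1(i) then shows that $Z_\Lambda(h)\ne0$ for $\operatorname{Re}h>0$, and $Z_\Lambda$ is even. The functions $Z_\Lambda^{1/|\Lambda|}$ are locally uniformly bounded on this half-plane and converge for real $h$. The theorems of Vitali and Hurwitz give part 1.

For uniqueness, fix $h_0\ge0$. Call $\nu\in\mathcal G(h_0)$ *maximal* if either $h_0>0$, or $h_0=0$ and $\nu(\bar\psi_0)=m_*$. We show that there is at most one maximal measure.

The plan is to compare $\nu$ with $\mu_{\Lambda,h}$ through sparse noisy observations of $\omega'$. Each observation inserts pins, so Lemma 4.2 remains available. The use of a small field follows Ruelle [R], and sparse observations are a device from statistical inference [M].

### 5.1 Entropy

If $h_0>0$, set $h=h_0$ and $I(h)=0$ throughout. If $h_0=0$, take $0<h\le1$ and set $I(h)=p(h)-p(0)-hm_*$. In both cases $I(h)/h\to0$ as $h\to h_0$.

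Write $\mu=\mu_{\Lambda,h}$ for a cube $\Lambda$, and let $\nu_\Lambda$ be the marginal of $\nu$. For maximal $\nu$, the relative entropy satisfies
$$\operatorname{Ent}(\nu_\Lambda|\mu)\le|\Lambda|\,(I(h)+o(1))\qquad\text{as }\Lambda\uparrow\mathbb Z^d.\tag{5.1}$$

Indeed, given the exterior spins, $\nu_\Lambda$ is $\mu_{\Lambda,h_0}$ tilted by $e^{B}$, where $B$ is the interaction across the boundary. By Jensen's inequality, this tilted measure $\pi$ has entropy at most $\pi(B)-\mu_{\Lambda,h_0}(B)$ relative to $\mu_{\Lambda,h_0}$. Convexity and the second moment bounds give $\operatorname{Ent}(\nu_\Lambda|\mu_{\Lambda,h_0})=o(|\Lambda|)$. Changing the field to $h$ adds
$$\log\frac{Z_\Lambda(h)}{Z_\Lambda(h_0)}-(h-h_0)|\Lambda|\,\nu(\bar\psi_0).$$
This proves (5.1). Since entropy is nonnegative, the same computation and rotation invariance show that
$$|\nu(\bar\omega_0)|\le m_*\qquad\text{for every }\nu\in\mathcal G(0).\tag{5.2}$$

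### 5.2 Dilute pins

Fix points $u_j=(x_j,\tau_j)$ and centres $c_j\in\mathbb R^{N-1}$, for $j\le k$. Let $\Lambda^\circ=\{y:y+x_j\in\Lambda\text{ for all }j\}$. For $v=(y,\theta)\in\Lambda^\circ\times\mathbb T$, set
$$F_v=\exp\Big(-\frac12\sum_j|\omega'(u_j+v)-c_j|^2\Big).$$
Write $\int dv$ for $\sum_{y\in\Lambda^\circ}\int_{\mathbb T}d\theta$.

Let $w:\Lambda^\circ\times\mathbb T\to[0,1]$ be measurable and let $\varepsilon\le\frac12$. Define a random set $\eta$ with law $\mathbb P_{\varepsilon w}$ as follows. Independently for each $y$, it contains one point $(y,\theta)$ with probability $\varepsilon w(y,\theta)d\theta$, and otherwise no point above $y$.

Put $F_\eta=\prod_{v\in\eta}F_v$ and $\rho_\eta=F_\eta\,\mu/\mu(F_\eta)$. These measures are regular with a common $M$.

**Lemma 5.1.** *There is $C$, independent of $\Lambda$, $h$ and $w$, such that for $\varepsilon\le h/C$,*
$$\mathbb E_{\varepsilon w}\log\mu(F_\eta)\le\varepsilon\int w(v)\log\mu(F_v)\,dv+C\varepsilon^2|\Lambda|/h.$$

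*Proof.* We use two simple facts. First, Jensen's inequality and Lemma 4.1(iii) bound $\rho_\eta(F_v)$ and $\rho_\eta(F_vF_{v'})$ below by a positive constant. Second, erasing the point above a given site increases the expectation of a nonnegative function of $\eta$ by a factor of at most $2$. This holds because erasing has the same effect as conditioning the site to be empty.

Write $T_\eta=T_{\rho_\eta}$ and $Y(u)=\mathbb E_{\varepsilon w}\int_{\Lambda\times\mathbb T}T_\eta(u,u')du'$. Identity (4.3) with $S=\Lambda$ and $f=\varphi(u)$ reads
$$h\int T_\eta(u,u')\,du'=\rho_\eta(\psi(u))+\sum_{v\in\eta}\frac{\rho_{\eta\setminus v}(\varphi(u)L_\Lambda F_v)}{\rho_{\eta\setminus v}(F_v)}.$$
Here $L_\Lambda F_v$ is a sum of the variables $\varphi(u_j+v)$, each multiplied by a bounded function of $\omega'$. By (4.1), the term indexed by $v$ is at most $C\sum_jT_{\eta\setminus v}(u,u_j+v)$. Taking expectations gives $hY(u)\le C+C\varepsilon Y(u)$. Hence, for $\varepsilon/h$ small enough,
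$$Y(u)\le C/h.\tag{5.3}$$

The function $q(\varepsilon)=\mathbb E_{\varepsilon w}\log\mu(F_\eta)$ is a polynomial. It satisfies $q(0)=0$, $q'(0)=\int w(v)\log\mu(F_v)dv$, and
$$q''(\varepsilon)=\iint_{y\ne y'}w(v)w(v')\,\mathbb E_{\varepsilon w}\log\frac{\rho(F_vF_{v'})}{\rho(F_v)\rho(F_{v'})}\,dv\,dv'.$$
Here $\rho$ is $\rho_\eta$ with the points above $y$ and $y'$ erased. The logarithm equals
$$\int_0^1\!\!\int_0^1\operatorname{Cov}_{\rho_{s,t}}(\log F_v,\log F_{v'})\,ds\,dt,\qquad\rho_{s,t}\propto F_v^sF_{v'}^t\,\rho.$$
By Lemma 4.2(b) and then (4.1), it is at most $C\sum_{j,l}T_\rho(u_j+v,u_l+v')$. So (5.3) gives $q''\le C|\Lambda|/h$, and Taylor's formula finishes the proof. ∎

### 5.3 The law of $\omega'$ is unique

Let $\nu$ be maximal. The quantity $n(v)=\nu(F_v)$ depends only on $\theta$. Consider two laws for the pair $(\omega,\eta)$.

- Under $\mathbf P$, sample $\omega$ from $\nu_\Lambda$, then $\eta$ from $\mathbb P_{\varepsilon w}$ with $w(v)=F_v(\omega)$.
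- Under $\mathbf Q$, sample $\eta$ from $\mathbb P_{\varepsilon n}$, then $\omega$ from $\rho_\eta$.

With bars denoting averages over $\theta$,
$$\frac{d\mathbf P}{d\mathbf Q}=\frac{d\nu_\Lambda}{d\mu}\;\mu(F_\eta)\prod_{v\in\eta}\frac1{n(v)}\prod_{y\text{ empty}}\frac{1-\varepsilon\bar F_y}{1-\varepsilon\bar n}.$$
The $\mathbf P$-expectation of the logarithm is nonnegative. In the last product, each site contributes at most $2\varepsilon^2$ to this expectation, by $\log a\le a-1$ and $\nu(\bar F_y)=\bar n$. Applying Lemma 5.1 conditionally on $\omega$, we get
$$\int n(v)\log\frac{n(v)}{\mu(F_v)}\,dv\le\frac{\operatorname{Ent}(\nu_\Lambda|\mu)}\varepsilon+\frac{C\varepsilon|\Lambda|}h.\tag{5.4}$$

Let $\gamma_{\Lambda,h}$ be the law of $(\omega'_{x_j+y}(\tau_j))_{j\le k}$ under $\mu$, with $y$ uniform in $\Lambda^\circ$. These laws are tight. Choose a limit point $\gamma$, taking first $\Lambda\uparrow\mathbb Z^d$ and then $h\to h_0$. It depends neither on $\nu$ nor on $c=(c_j)$.

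Put $\Gamma_c(\cdot)=e^{-|\cdot-c|^2/2}$, and write $n_c$ for $n$. Note that $\mu(F_v)$ does not depend on $\theta$. Take $\varepsilon=\delta h$ in (5.4), apply Jensen's inequality in $y$, and use (5.1):
$$\int_{\mathbb T}n_c(\theta)\log\frac{n_c(\theta)}{\gamma_{\Lambda,h}(\Gamma_c)}\,d\theta\le\frac{I(h)}{\delta h}+C\delta+o(1).$$
Let $\Lambda\uparrow\mathbb Z^d$, then $h\to h_0$, then $\delta\downarrow0$. For every $c$ we obtain
$$\int_{\mathbb T}\Psi\big(n_c(\theta),\gamma(\Gamma_c)\big)\,d\theta\le\int_{\mathbb T}\big(\gamma(\Gamma_c)-n_c(\theta)\big)\,d\theta,$$
where $\Psi(a,b)=a\log(a/b)-a+b$.

The right side has Lebesgue integral zero in $c$. The function $\Psi$ is nonnegative and vanishes only when $a=b$. By continuity, $n_c(0)=\gamma(\Gamma_c)$ for all $c$. Gaussian convolution is injective, so $(\omega'(u_j))_j$ has law $\gamma$ under $\nu$. Thus all maximal measures give the same law to $\omega'$.

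### 5.4 The remaining component

Let $\kappa^0$ be the conditional law of $\varphi_\Lambda$ given $\omega'_\Lambda$ under $\mu$. For scalar exterior loops $\xi$, let $\kappa^\xi$ be its tilt by $e^{B(\xi)}$, where
$$B(\xi)=\sum_{x\in\Lambda,\,y\notin\Lambda}J_{xy}(\varphi_x,\xi_y).$$
Take $\xi$ to be the exterior values of $\varphi$ under a maximal $\nu$. By the DLR equations, $\kappa^\xi$ is then the conditional law of $\varphi_\Lambda$ given all other variables.

Put $\Phi=\sum_{x\in\Lambda}\bar\varphi_x$. We claim that
$$\nu[\kappa^{|\xi|}(\Phi)]=o(|\Lambda|).\tag{5.5}$$

Write $B=B(|\xi|)$. By symmetry, $\kappa^0(e^B)\ge1$. For $t>0$, the Jensen and Cauchy–Schwarz inequalities give
$$0\le t\,\kappa^{|\xi|}(\Phi)\le\tfrac12\log\kappa^0(e^{2t\Phi})+\tfrac12\log\kappa^0(e^{2B}).$$
Let $\Theta=M\sum\|\omega_x\|^2$, summed over $x\in\Lambda$ within distance $R$ of $\Lambda^c$. Then
$$2B\le\Theta+\sum_{x\in\Lambda,\,y\notin\Lambda}J_{xy}\|\xi_y\|^2,$$
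and the last sum has $\nu$-expectation $o(|\Lambda|)$.

For positive $g(\omega_\Lambda)$, the entropy inequality gives
$$\nu[\log\kappa^0(g)]\le\operatorname{Ent}(\nu_\Lambda|\mu)+\log\mu(g).$$
We apply it to $e^\Theta$ and to $e^{2t\Phi}$. By Jensen's inequality, $\log\mu(e^\Theta)$ is at most the mean of $\Theta$ in the measure tilted by $e^\Theta$. That mean is $o(|\Lambda|)$ by Lemma 4.1(iii). By rotation invariance, for $t\le h$,
$$\log\mu(e^{2t\Phi})=\log\frac{Z_\Lambda(\sqrt{h^2+4t^2})}{Z_\Lambda(h)}\le\frac{C|\Lambda|t^2}h.$$
With $t=\delta h$ we conclude that
$$\limsup_\Lambda\frac{\nu[\kappa^{|\xi|}(\Phi)]}{|\Lambda|}\le\frac{I(h)}{\delta h}+C\delta.$$
The left side does not depend on $h$ or $\delta$. This proves (5.5).

Now let $g$ be a bounded $1$-Lipschitz function of $(\omega(u_j))_{j\le k}$. Let $g_v$ be its translate by $v$, and put $\Sigma_v=\sum_j\varphi(u_j+v)$. Both $\Sigma_v+g_v$ and $\Sigma_v-g_v$ increase with $\varphi$. For $\zeta=\xi$ and for $\zeta=0$ we have $-|\xi|\le\zeta\le|\xi|$, so FKG monotonicity and symmetry give
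$$|\kappa^{|\xi|}(g_v)-\kappa^\zeta(g_v)|\le\kappa^{|\xi|}(\Sigma_v)-\kappa^\zeta(\Sigma_v)\le2\kappa^{|\xi|}(\Sigma_v).$$
Since $\kappa^{|\xi|}(\varphi(u))\ge0$ for all $u$, it follows that
$$\int\big|\nu(g_v)-\nu[\kappa^0(g_v)]\big|\,dv\le4k\,\nu[\kappa^{|\xi|}(\Phi)]=o(|\Lambda|).$$

The term $\nu[\kappa^0(g_v)]$ depends only on the law of $\omega'$. By §5.3 and translation invariance, any two maximal measures therefore agree on $g_{(0,\theta)}$ for almost every $\theta$. By continuity they agree on $g$. Hence they are equal.

### 5.5 Existence and decay

Torus limits show that $\mathcal G(h)$ is nonempty. For $h>0$, convexity shows that the torus magnetization tends to $p'(h)$, and $p'(h)\to m_*$ as $h\downarrow0$. A diagonal limit gives a maximal element of $\mathcal G(0)$.

If $m_*>0$, rotating this element gives other elements. If $m_*=0$, every element is maximal by (5.2). This proves part 3 and the uniqueness in part 2.

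For the decay, work on a torus with $h>0$, and put $a(r)=\sum_{|y|>r}\mu(\bar\varphi_0\bar\varphi_y)$. Apply (4.3) with $f=\bar\varphi_0$. The choice $S=\Lambda$ gives $a(-1)\le C/h$. The choice $S=\{|y|>r\}$ with $r\geq0$, together with Lemma 4.2(b), gives
$$h\,a(r)=\sum_{y\in S,\,z\notin S}J_{yz}\,\mu\big(\bar\varphi_0\,[(\psi_y,\varphi_z)-(\varphi_y,\psi_z)]\big)\le C\big(a(r-R)-a(r+R)\big).$$
Since $a$ is nonincreasing, $(1+h/C)\,a(r+R)\le a(r-R)$. Hence $a(r)\le Ch^{-1}e^{-chr}$.

Lemma 4.2(a) transfers this bound to covariances of components of $\omega'$. Covariances between $\varphi$ and $\omega'$ vanish by symmetry. The bounds pass to infinite volume. ∎

### 5.6 Proof of the Corollary

(a) In two dimensions every Gibbs measure of the rotator model is $SO(N)$-invariant [DS]. The measure in Theorem B(3) therefore has $m_*=0$, and uniqueness follows.

(b) In all three models, $Z_\Lambda$ is even, has order less than two, and has only imaginary zeros. As in [N2], Hadamard's theorem gives, for real $h$,
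$$\frac{Z_\Lambda(h)}{Z_\Lambda(0)}=\prod_j\Big(1+\frac{h^2}{r_j^2}\Big)\le\exp\Big(\frac{h^2}2\operatorname{Var}_{\mu_{\Lambda,0}}\sum_x\bar\psi_x\Big).\tag{5.6}$$
Under the stabilization condition, [KKK, §§4.4–4.6] shows that fluctuations are normal at every temperature. In particular, the variance in (5.6) is $O(|\Lambda|)$. So $p(h)-p(0)=O(h^2)$ and $m_*=0$. ∎

## 6. Proof of Theorem C

### 6.1 The Simon inequality

Write $\langle\cdot\rangle$ for $\mu_{\Lambda,0}$. Let $U=\bar\omega_o$, $Y=\bar\omega_z$ and $X=\omega_x(\tau)+\omega_y(\tau)$, with subscripts on these vectors denoting components. By $O(N)$ invariance, the joint cumulant of $(U_a,Y_b,X_c,X_e)$ has the form
$$\alpha\,\delta_{ab}\delta_{ce}+\beta\,(\delta_{ac}\delta_{be}+\delta_{ae}\delta_{bc}).$$

Tilt the measure by $e^{sX_2}$. By Lemma 4.2(a), the function
$$s\mapsto\operatorname{Cov}_s(U_1,Y_1)-\operatorname{Cov}_s(U_2,Y_2)$$
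is nonnegative. It vanishes at $s=0$, where its second derivative is $\alpha-(\alpha+2\beta)$. Hence $\beta\le0$, which says
$$\langle U_1Y_2X_1X_2\rangle\le\langle U_1X_1\rangle\langle X_2Y_2\rangle.\tag{6.1}$$

Following [AS], apply (4.3) to $f=\bar\varphi_o\bar\psi_z$:
$$G(o,z)=\sum_{x\in S,\,y\notin S}J_{xy}\int_{\mathbb T}\big\langle\bar\varphi_o\bar\psi_z\,(\varphi_x\psi_y-\psi_x\varphi_y)(\tau)\big\rangle\,d\tau.$$
Every monomial in the spin components has nonnegative expectation. This is Griffiths' first inequality, obtained by expanding the interaction in a power series, after discretizing time for the crystal. So the integrand is at most $\langle U_1Y_2X_1X_2\rangle$. Now (6.1) and time-translation invariance give part 1.

### 6.2 Finite susceptibility

We use a finite-size criterion as in [S1]. Keep $J$ in a bounded interval. For $r\le L-2$ put
$$b_r=2J\sum_{x\sim y,\ |x|\le r<|y|}\big(G(0,x)+G(0,y)\big).$$
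Part 1 and translation invariance on the torus give
$$\chi_L\le C(r+1)^d+b_r\chi_L,\qquad G(0,z)\le b_r\max_{|w|\le r+1}G(w,z)\quad(|z|>r).$$
Therefore
$$b_r\le\tfrac12\quad\Longrightarrow\quad\chi_L\le C(r+1)^d\ \text{ and }\ G(0,z)\le C\,2^{-|z|/(r+1)}.\tag{6.2}$$

By Lemma 4.2(b), integrated over times,
$$|\partial_JG(0,x)|\le\sum_{y\sim z}\big|\operatorname{Cov}\big(\bar\varphi_0\bar\varphi_x,(\omega_y,\omega_z)\big)\big|\le C\chi_L.$$
So, as long as $b_r\le\frac12$, the derivative $\partial_Jb_r$ is bounded independently of $L$. Hence there is $\varepsilon_r>0$, independent of $L$, such that
$$b_r(J)\le\tfrac14\ \text{ and }\ |J'-J|\le\varepsilon_r\quad\Longrightarrow\quad b_r(J')\le\tfrac12.\tag{6.3}$$

Let $J\in\mathcal D$. Since $\sum_rb_r\le C\chi_L$, there is $r_0$ such that every large torus has $b_r\le\frac14$ for some $r\le r_0$. By (6.2) and (6.3), a neighbourhood of $J$ lies in $\mathcal D$, and $G$ decays exponentially, uniformly in $L$.

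By (5.6) on tori, $m_*=0$. So $\mathcal G(0)$ consists of one measure $\nu_J$, which is the limit of the torus measures. This proves part 2.

### 6.3 The critical state

Since $\mathcal D$ is open and contains $0$, we have $J_c>0$ and $J_c\notin\mathcal D$. Let $\nu_c$ be any limit point of $\nu_J$ as $J\uparrow J_c$. It belongs to $\mathcal G(0)$ at $J_c$.

Suppose that $b_r<\frac14$ in $\nu_c$ for some $r$. Then for some $J\in(J_c-\varepsilon_r,J_c)$, the same holds on all large tori. By (6.3) and (6.2), $J_c\in\mathcal D$, a contradiction. So $b_r\ge\frac14$ in $\nu_c$ for all $r$, which gives the stated lower bound. This holds for every limit point, so Fatou's lemma shows that the susceptibility diverges as $J\uparrow J_c$.

Finally, the infrared bound [FSS; KKK, §3.2] states that on the torus, for $k\ne0$,
$$0\le\hat G(k)\le\Big(2J\sum_{j=1}^d(1-\cos k_j)\Big)^{-1}.$$
For $J<J_c$ it passes to $\nu_J$, by the uniform exponential decay. The right side is integrable when $d\ge3$. Letting $J\uparrow J_c$, we find that the spectral measure of $G$ in $\nu_c$ has an integrable density. The Riemann–Lebesgue lemma gives $G(0,x)\to0$. ∎
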